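\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent{\bf #1}: }{\hspace*{\fill}$\Box$\medskip}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fk}{f_{\mathrm{KPZ}}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}

\begin{document}
\begin{titlepage}
\begin{center}
\vspace*{2cm}
{\Large\bf Pointwise KPZ scaling for non-integrable\\[1ex] interacting Brownian motions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
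\vspace{4cm}
\textbf{Abstract.} We study a stationary chain of Brownian motions with a smooth, uniformly convex nearest neighbor potential and a fixed asymmetry between left and right. If the macroscopic current has nonzero curvature, then the space-time covariance of any two local observables, multiplied by $t^{2/3}$, converges to the KPZ scaling function of Pr\"ahofer and Spohn. The convergence holds at single sites, uniformly over the lattice, with no averaging in space or time. As consequences, the variance of the semigroup applied to a generic local function decays as $t^{-2/3}$, and the second class particle satisfies a local limit theorem. The main tool is an approximate Galilean symmetry of the chain, which leads to an Oleinik inequality for conditional expectations.
\end{titlepage}

\section{Time correlations of nonreversible chains}\label{sec1}

In 1985 van Beijeren, Kutner, and Spohn \cite{vBKS} predicted that in a driven one-dimensional system with one conservation law a small excess of mass spreads over a distance of order $t^{2/3}$. Later Pr\"ahofer and Spohn \cite{PS04} computed the shape of the spreading peak. Let $S(j,t)$ be the stationary covariance of the conserved field at $(0,0)$ and at $(j,t)$. Then the prediction of Kardar-Parisi-Zhang (KPZ) universality is
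\begin{equation}\label{1.1}
S(j,t)\simeq\chi\,(\Gamma t)^{-2/3}\fk\big((\Gamma t)^{-2/3}(j-vt)\big).
\end{equation}
The susceptibility $\chi$, the velocity $v$, and the coefficient $\Gamma$ depend on the model, while the probability density $\fk$ does not. Eq.~(\ref{1.1}) is also the building block of nonlinear fluctuating hydrodynamics \cite{Sp14}.

The known proofs concern exactly solvable models, such as the totally asymmetric exclusion process \cite{FS06,BFP}, and the asymmetric exclusion process and the stochastic six-vertex model \cite{Ag18,LS23}. They obtain $S$ as the second difference of a height variance, and hence yield (\ref{1.1}) only after averaging over order $t^{2/3}$ sites. We do not know of a published proof of (\ref{1.1}) at a single site, even for a solvable model. Here we give such a proof for a class of models with no exact solution.

The models are the chains put forward by Sasamoto and Spohn \cite{SS15},
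\begin{equation}\label{1.2}
\dd x_j=\big(pV'(x_{j+1}-x_j)-qV'(x_j-x_{j-1})\big)\dd t+\dd B_j,\qquad j\in\Z .
\end{equation}
The $B_j$ are independent standard Brownian motions, $p,q\geq0$, and $p+q=1$. The stretch $r_j=x_j-x_{j-1}$ is locally conserved. For every pressure $P$, independent stretches with density proportional to $\ee^{-V(u)-Pu}$ are stationary. If $P(\ell)$ is the pressure at which the mean stretch equals $\ell$, then the macroscopic current is $-\gamma P(\ell)$, with $\gamma=q-p$. It is conjectured in \cite{SS15} that the chain is in the KPZ class whenever $\gamma P''(\ell)\neq0$.

Exact formulas are available for point interactions \cite{SS15,FSW} and for $V(u)=\ee^{-u}$ with $q=1$ \cite{IS17}. For other potentials the two closest results are as follows. Diehl, Gubinelli, and Perkowski \cite{DGP} let $\gamma\to0$ and derive the stochastic Burgers equation. Landon, Noack, and Sosoe \cite{LNS} keep $q=1$ and prove that the height variance is of order $t^{2/3}$, for a class of convex potentials modeled on the exponential.

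In this paper $\gamma\neq0$ is fixed and $V$ is any uniformly convex potential with bounded higher derivatives. For $P''(\ell)\neq0$ we prove (\ref{1.1}) with an error $o(t^{-2/3})$, uniformly in $j$, and its analogue for all pairs of local observables. This is Theorem \ref{th1}, our main result. Non-convex potentials, singular potentials, and flat or wedge initial data are not covered.

The difficulty is to show that $S(j,t)$ varies only on the scale $t^{2/3}$. Our guide is the inviscid Burgers equation $\partial_tu=\frac12\lambda\partial_yu^2$. By Galilean invariance,
\begin{equation}\label{1.3}
\lambda t\,u(y,t)=\text{(foot of the characteristic through $(y,t)$)}-y .
\end{equation}
Characteristics do not cross, so the right side has slope at least $-1$. This is Oleinik's inequality \cite{Ol57}. The stochastic Burgers equation also has an exact Galilean symmetry, see \cite{GK} for its use in deriving exponents. The chain (\ref{1.2}) has none. We construct a vector field which changes the mean stretch and whose commutator with the generator is, up to a controlled error, a multiple of the generator. It yields (\ref{1.3}) with an error $t^{1/2}(\log t)^C$, where $u$ is the conditional expectation of the stretch given the initial configuration. Since the error is much smaller than $t^{2/3}$, Oleinik's inequality survives, and together with translation invariance it gives the required regularity. This part, Sections \ref{sec3} to \ref{sec5}, uses no exact solution.

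To identify the limit, we show in Section \ref{sec6} that a large viscosity can be added to (\ref{1.2}) with little effect. This connects to \cite{DGP} and to the exact solution of the stationary KPZ equation \cite{BCFV}. The idea of varying the symmetric part of the generator is due to Quastel and Sarkar \cite{QS}. For the stochastic Burgers equation it is carried out by Gr\"afner, Gubinelli, and Perkowski \cite{GGP}, following drafts cited there, through the Cole-Hopf formula and a correlation inequality. Our chain has no Cole-Hopf formula, and we use a martingale instead.

\section{Long time tails at a single site}\label{sec2}

We assume throughout that $V\in C^\infty(\R)$ and
\begin{equation}\label{2.1}
0<c_-\leq V''\leq c_+<\infty,\qquad \sup_u|V^{(k)}(u)|<\infty\quad\text{for all }k\geq3 .
\end{equation}
Fix $P\in\R$ and let $\mu$ be the product measure on $\R^\Z$ with single site density proportional to $\ee^{-V(u)-Pu}$. The mean, variance, and third cumulant of $r_0$ are denoted by $\ell$, $\chi$, and $\kappa$. Then $P'(\ell)=-1/\chi$ and $P''(\ell)=\kappa/\chi^3$, and we set
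\begin{equation}\label{2.2}
v=\gamma/\chi,\qquad \lambda=\gamma P''(\ell)=\gamma\kappa/\chi^3,\qquad \Gamma=\sqrt{2\chi}\,|\lambda| .
\end{equation}
The cumulant $\kappa$ is analytic in $P$. Unless $V$ is quadratic, it vanishes only on a discrete set of pressures.

The stretches form a Markov process $r(t)$ with invariant measure $\mu$, see \cite{DGP}, Section 2. Unless stated otherwise, $r(0)$ has law $\mu$. We write $\langle\cdot\rangle$ for the average under $\mu$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\mu)$, and $T_t$ for the semigroup. Its adjoint $T_t^*$ is the semigroup with $p$ and $q$ interchanged. Thus $S(j,t)=\langle r_0-\ell,T_t(r_j-\ell)\rangle$.

A \textit{local function} is a smooth function $\phi$ of finitely many stretches which, together with each of its derivatives, grows at most polynomially. Its translate by $j$ is $\phi_j$, and
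\begin{equation}\label{2.3}
\dot\phi=\frac{\dd}{\dd\ell}\langle\phi\rangle=\frac1\chi\sum_j\langle\phi,r_j-\ell\rangle .
\end{equation}
Finally $\fk=\frac14g_{\mathrm{BR}}''$, where $g_{\mathrm{BR}}(w)$ is the variance of the Baik-Rains distribution $F_w$. It is a smooth, even probability density \cite{PS04,FS06}.

\begin{theorem}\label{th1}
Let $\lambda\neq0$ and let $\phi,\psi$ be local functions. Then
\begin{equation}\label{2.4}
\lim_{t\to\infty}\,\sup_{j\in\Z}\Big|(\Gamma t)^{2/3}\,\Cov\big(\psi(r(0)),\phi_j(r(t))\big)-\chi\,\dot\psi\,\dot\phi\,\fk\Big(\frac{j-vt}{(\Gamma t)^{2/3}}\Big)\Big|=0 .
\end{equation}
\end{theorem}

The choice $\phi=\psi=r_0$ gives (\ref{1.1}). The theorem rests on the following estimates. Here and below $C$ is a constant which may change from line to line. It depends only on $V$, $P$, $p$, and the local functions involved.

\begin{theorem}\label{th2}
Let $\lambda\neq0$ and let $\phi$ be a local function. For all $t\geq2$ and $j\in\Z$,
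\begin{align}
\big\|T_t\big(\phi-\langle\phi\rangle-\dot\phi\,(r_0-\ell)\big)\big\|&\leq Ct^{-1/2}(\log t)^C,\label{2.5}\\
\|T_t(r_0-\ell)\|&\leq Ct^{-1/3},\label{2.6}\\
\|T_t(r_j-r_0)\|&\leq C|j|^{1/2}t^{-2/3}+Ct^{-1/2}(\log t)^C.\label{2.7}
\end{align}
\end{theorem}

Given the path $r(\cdot)$, let $X_t$ be the walk which jumps from $j$ to $j+1$ at rate $qV''(r_j(t))$ and to $j-1$ at rate $pV''(r_j(t))$. It transports an infinitesimal excess of stretch, and so it is the second class particle of the chain.

\begin{cor}\label{cor3}
Let $\lambda\neq0$ and let $\phi$ be a local function with $\dot\phi\neq0$.\\
(i) For large $t$ one has $C^{-1}t^{-2/3}\leq\|T_t\phi-\langle\phi\rangle\|^2\leq Ct^{-2/3}$.\\
(ii) Along the characteristic,
\[
\lim_{t\to\infty}t^{-4/3}\,\Var\Big(\int_0^t\phi_{\lfloor vs\rfloor}(r(s))\,\dd s\Big)=\tfrac92\chi\,\dot\phi^2\,\Gamma^{-2/3}\fk(0).
\]
(iii) If $X_0=0$, then $(\Gamma t)^{2/3}\Prob(X_t=j)-\fk\big((\Gamma t)^{-2/3}(j-vt)\big)\to0$ uniformly in $j$.
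\end{cor}

The equations for the stretches do not change when a linear function is added to $V$. After also shifting $r_j$ by $\ell$, we may assume that $P=0$, $\ell=0$, and $\int\ee^{-V}=1$. The reflection $r_j\mapsto r_{-j}$ interchanges $p$ and $q$, so we may also assume $\gamma>0$. These conventions are in force from now on.

\section{Two random walks}\label{sec3}

In Sections \ref{sec3} to \ref{sec6} we work on the ring $\Z_n=\Z/n\Z$, where $n$ is a large power of $2$. The notation of Section \ref{sec2} is kept and constants do not depend on $n$. The passage to $\Z$ is made in Appendix \ref{appB}.

We include a viscosity $\nu\geq1$. Set $a=(\nu-\gamma)/2$, $b=(\nu+\gamma)/2$, $V_j'=V'(r_j)$, $V_j''=V''(r_j)$, and consider
\begin{equation}\label{3.1}
\dd r_j=\big(aV'_{j+1}-\nu V'_j+bV'_{j-1}\big)\dd t+\sqrt\nu\,(\dd B_j-\dd B_{j-1}).
\end{equation}
The chain (\ref{1.2}) is the case $\nu=1$, $a=p$, $b=q$. Let $\partial_j=\partial/\partial r_j$. Its adjoint in $L^2(\mu)$ is $\partial_j^*=V_j'-\partial_j$, and the $\partial_j^*$ commute with each other. Define
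\[
D_j=\partial_j-\partial_{j+1},\quad J_j=bD_j-aD_{j-1},\quad \tilde J_j=aD_j-bD_{j-1},\quad K_j=a\partial_j-b\partial_{j+1}.
\]
Then $J_j=K_j-K_{j-1}$ and $\sum_j\partial_jf\,J_jg=\sum_j\tilde J_jf\,\partial_jg$. The generator of (\ref{3.1}) and its adjoint are
\begin{equation}\label{3.2}
L=-\sum_j\partial_j^*J_j,\qquad L^*=-\sum_j\partial_j^*\tilde J_j ,
\end{equation}
and therefore
\begin{equation}\label{3.3}
\partial_jL=L\partial_j-V_j''J_j,\qquad \partial_jL^*=L^*\partial_j-V_j''\tilde J_j .
\end{equation}
The symmetric part of $L$ is $-\frac\nu2\sum_jD_j^*D_j$, and the antisymmetric part does not depend on $\nu$. Differentiating $\|T_s^*f\|^2$ gives the energy bound
\begin{equation}\label{3.4}
\nu\int_0^t\sum_j\|D_jT_s^*f\|^2\,\dd s\leq\|f\|^2 .
\end{equation}

Given the path $r(\cdot)$, we define two walks on $\Z_n$, in the spirit of the Helffer-Sj\"ostrand representation \cite{HS,GOS}. Both jump from $j$ to $j-1$ at rate $aV_j''$. The walk $X_t$ jumps from $j$ to $j+1$ at rate $bV_j''$, and the walk $Y_t$ does so at rate $bV_{j+1}''$. The expectation with $r(0)=r$ and the walk starting at $j$ is $\E_{r,j}$. For a family of functions $\Psi=(\Psi_j)_{j\in\Z_n}$ we write
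\[
D^*\Psi=\sum_jD_j^*\Psi_j,\qquad (Q_t\Psi)_j(r)=\E_{r,j}\big(\Psi_{Y_t}(r(t))\big).
\]
The generator of $Q_t$ is
\[
(\mathcal L\Psi)_j=L\Psi_j+aV_j''(\Psi_{j-1}-\Psi_j)+bV''_{j+1}(\Psi_{j+1}-\Psi_j).
\]
We also need the density of $Y$-walks started from all sites,
\begin{equation}\label{3.5}
\rho_j(t)=\sum_k\Prob\big(Y_t=j\,\big|\,Y_0=k,\,r(\cdot)\big),\qquad \sum_j\rho_j(t)=n .
\end{equation}

Let $\mathcal C$ be the class of smooth functions on $\R^n$ with derivatives of all orders growing at most polynomially. The noise in (\ref{3.1}) is additive. By (\ref{2.1}), all derivatives with respect to $r(0)$, both of $r(t)$ and of the conditional transition probabilities of the walks, are bounded on finite time intervals. Hence all our semigroups preserve $\mathcal C$, and by It\^o's formula they give the unique solutions of their backward equations in this class. This justifies the differentiations and integrations by parts below.

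\begin{lemma}\label{le1}
Let $g$ and $\Psi_j$ belong to $\mathcal C$. Then\\
(i) $\partial_jT_tg(r)=\E_{r,j}\big((\partial_{X_t}g)(r(t))\big)$,\\
(ii) $\sum_j|D_jT_tg|\leq T_t\sum_j|D_jg|$,\\
(iii) $T_tD^*\Psi=D^*Q_t\Psi$,\\
(iv) $K_jT_tg=(Q_tKg)_j$, where $Kg=(K_jg)_{j\in\Z_n}$,\\
(v) $b\rho_{j-1}(t)\geq a\rho_j(t)$.
\end{lemma}
\begin{proof}
(i) By (\ref{3.3}), $\xi_j=\partial_jT_tg$ solves
\[
\partial_t\xi_j=L\xi_j+aV_j''(\xi_{j-1}-\xi_j)+bV_j''(\xi_{j+1}-\xi_j),
\]
which is the backward equation of $(r(t),X_t)$.\smallskip\\
(ii) Linearizing (\ref{3.1}), the derivative of $r_j(t)$ in the initial direction $D_k$ equals $w_{jk}-w_{j-1,k}$, where $w_{jk}(0)=\delta_{jk}$ and
\[
\partial_tw_{jk}=aV''_{j+1}(w_{j+1,k}-w_{jk})+bV_j''(w_{j-1,k}-w_{jk}).
\]
Thus $w_{jk}\geq0$ and $\sum_kw_{jk}=1$. Now use $D_kT_tg=\E_r\sum_jw_{jk}(t)(D_jg)(r(t))$.\smallskip\\
(iii) By (\ref{3.3}), $D_jL^*f=L^*D_jf-V_j''\tilde J_jf+V''_{j+1}\tilde J_{j+1}f$. Take the scalar product with $\Psi_j$, sum over $j$, and collect the coefficient of $D_jf$. The result is $\langle L^*f,D^*\Psi\rangle=\sum_j\langle D_jf,(\mathcal L\Psi)_j\rangle$. Hence $LD^*=D^*\mathcal L$.\smallskip\\
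(iv) By (\ref{3.3}), $K_jL=LK_j-aV_j''J_j+bV''_{j+1}J_{j+1}$. Since $J_j=K_j-K_{j-1}$, this says $KL=\mathcal LK$.\smallskip\\
(v) Set $\zeta_j=b\rho_{j-1}-a\rho_j$. The forward equation of $Y$ reads $\partial_t\rho_j=V_j''\zeta_j-V''_{j+1}\zeta_{j+1}$. Hence
\[
\partial_t\zeta_j=bV''_{j-1}\zeta_{j-1}+aV''_{j+1}\zeta_{j+1}-\nu V_j''\zeta_j .
\]
This is the forward equation of $X$, which preserves positivity, and $\zeta_j(0)=\gamma>0$.
\end{proof}

\section{Local functions as divergences}\label{sec4}

In this section and the next, $\nu=1$. We write local functions in the form $D^*\Psi$, up to a small remainder, with pointwise bounds on $\Psi$. The construction goes through dyadic scales, as in the second order Boltzmann-Gibbs principle of Gon\c calves and Jara \cite{GJ}. It is also related to the flow lemma of Jara and Menezes \cite{JM}.

\begin{lemma}\label{le2}
Suppose that $\phi\in\mathcal C$ has mean zero in $r_j$ for all values of the other variables. Then $\phi=\partial_j^*u$, where $u\in\mathcal C$ depends on the same variables as $\phi$.
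\end{lemma}
\begin{proof}
Suppressing the other variables, set
\begin{equation}\label{4.1}
u(r_j)=\int_0^\infty\phi(r_j+s)\,\ee^{V(r_j)-V(r_j+s)}\dd s=-\int_0^\infty\phi(r_j-s)\,\ee^{V(r_j)-V(r_j-s)}\dd s .
\end{equation}
Use the first formula if $V_j'\geq0$ and the second one otherwise. Then the exponential is at most $\ee^{-c_-s^2/2}$. Hence $u$ and its derivatives in the other variables grow at most polynomially. The equation $\partial_ju=V_j'u-\phi$ controls the derivatives in $r_j$.
\end{proof}

All pointwise bounds will be expressed through the rotation invariant function
\[
W=1+\max_I\,|I|^{-1/2}\Big(\Big|\sum_{j\in I}r_j\Big|+\Big|\sum_{j\in I}V_j'\Big|\Big),
\]
where $I$ runs over the intervals of $\Z_n$. Both sums consist of independent, centered, sub-Gaussian terms, and there are at most $n^2$ intervals. Therefore
\begin{equation}\label{4.2}
\langle W^k\rangle\leq C_k(\log n)^{k/2}\quad\text{for all }k\geq1 .
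\end{equation}
Since $|r_j|\leq W$, every local function is bounded by $CW^C$.

For $l=1,2,4,\dots,n$ and $x\in\Z_n$ let $A_{x,l}=l^{-1}\sum_{j=x}^{x+l-1}\partial_j^*$. For $l<n$,
\begin{equation}\label{4.3}
A_{x,l}-A_{x,2l}=\sum_kw_l(k-x)D_k^*,
\end{equation}
where $w_l(k)=\min(k+1,2l-1-k)/2l$ for $0\leq k<2l$ and $w_l=0$ elsewhere on the ring. Note that $0\leq w_l\leq1$.

\begin{lemma}\label{le3}
Let $\psi$ be a local function, and let $\Pi$ be a product of $d\leq3$ operators, each equal to $A_{x,l}$ or, if $l<n$, to $A_{x,2l}$. Then
\begin{equation}\label{4.4}
|\Pi\psi_x|\leq CW^Cl^{-d/2}.
\end{equation}
If $\psi$ depends only on $r_0$, then also
\begin{equation}\label{4.5}
|\partial_j\Pi\psi_x|\leq CW^C\big(l^{-(d+1)/2}\,\mathbf 1(j\in[x,x+2l))+l^{-d/2}\,\mathbf 1(j=x)\big).
\end{equation}
\end{lemma}
\begin{proof}
Write the $i$-th operator as $\sum_j\alpha^i_j(V_j'-\partial_j)$, with $0\leq\alpha_j^i\leq1/l$. By the Leibniz rule, $\Pi\psi_x$ is a sum of a bounded number of products, in each of which the $d$ operators are divided into groups. One group, possibly empty, differentiates $\psi_x$. If it has $e$ members, then this factor and its derivatives are $O(W^Cl^{-e})$. Every other group, with $e\geq1$ members, contributes a factor
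\[
\pm\sum_j\alpha_j^{i_1}\cdots\alpha_j^{i_e}V^{(e)}(r_j).
\]
For $e=1$ it is at most $Wl^{-1/2}$ in absolute value, and for $e\geq2$ it is $O(l^{1-e})$. In both cases it is $O(Wl^{-e/2})$. Its derivative in $r_j$ is $O(l^{-e})$, hence $O(l^{-(e+1)/2})$, and vanishes unless $j\in[x,x+2l)$. Multiplying these bounds gives (\ref{4.4}) and (\ref{4.5}).
\end{proof}

\begin{pro}\label{pro1}
Let $\phi$ be a local function with $\langle\phi\rangle=0$ and $\dot\phi=0$. Then for $2\leq t\leq n$
\begin{equation}\label{4.6}
\|T_t\phi\|\leq C(\log n)^Ct^{-1/2}.
\end{equation}
\end{pro}
\begin{proof}
\textit{(i) representation.} We may assume that $\phi$ depends on $r_0,\dots,r_{j_0}$. Decompose $\phi$ into martingale differences along these variables. Lemma \ref{le2} then gives $\phi=\sum_{j=0}^{j_0}\partial_j^*u_j$. Since $\partial_j^*=\partial_0^*-\sum_{k=0}^{j-1}D_k^*$,
\[
\phi=\partial_0^*u+\sum_{k=0}^{j_0-1}D_k^*\tilde u_k ,
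\]
with local functions $u,\tilde u_k$ of $r_0,\dots,r_{j_0}$. Taking the scalar product with $\sum_jr_j$ shows that $\langle u\rangle=\chi\dot\phi=0$. So the same step applies to $u$, and
\[
\phi=(\partial_0^*)^2\psi+D^*\Psi^0 ,
\]
where $\psi$ and the $\Psi^0_k$ are local, and $\Psi_k^0=0$ unless $0\leq k<j_0$. Now $\partial_0^*=A_{0,1}$. Telescoping $A_{0,1}^2-A_{0,n}^2$ over dyadic $l$ and using (\ref{4.3}), we obtain $\phi=D^*\Psi+\omega$ with
\[
\Psi_k=\Psi_k^0+\sum_{l<n}w_l(k)(A_{0,l}+A_{0,2l})\psi,\qquad \omega=A_{0,n}^2\psi .
\]
By (\ref{4.4}), $|\Psi_k|\leq CW^C(1+k)^{-1/2}$ for $0\leq k<n$, and $|\omega|\leq CW^C/n$. By (\ref{4.2}), the term $T_t\omega$ satisfies the bound (\ref{4.6}).\medskip\\
\textit{(ii) propagation.} By rotation invariance, $\E\big(\rho_k(s)W(r(s))^C\big)$ does not depend on $k$. By (\ref{3.5}) it equals $\langle W^C\rangle$. Hence Jensen's inequality gives, for all $s$,
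\[
\sum_k\|(Q_s\Psi)_k\|^2\leq\sum_k\E\big(\rho_k(s)\Psi_k(r(s))^2\big)\leq C\langle W^C\rangle\sum_{k=0}^{n-1}\frac1{1+k}\leq C(\log n)^C .
\]
For $f\in\mathcal C$, by Lemma \ref{le1} (iii), the Schwarz inequality, and (\ref{3.4}),
\[
t\,\langle f,T_tD^*\Psi\rangle=\int_0^t\sum_k\big\langle D_kT_s^*f,(Q_{t-s}\Psi)_k\big\rangle\,\dd s\leq C(\log n)^Ct^{1/2}\|f\| .
\]
Since $\mathcal C$ is dense in $L^2(\mu)$, (\ref{4.6}) follows.
\end{proof}

\section{Approximate Galilean invariance, Oleinik inequality}\label{sec5}

Let $h_y$, $y\in\Z_n$, be the centered heights. They are the linear functions of $r$ determined by
\[
h_y-h_{y-1}=r_y-\frac1n\sum_jr_j,\qquad \sum_yh_y=0 .
\]
They satisfy $D_jh_y=\delta_{jy}-1/n$ and $\sum_j\partial_jh_y=0$. By Lemma \ref{le1} (ii), for all $s\geq0$ and every configuration,
\begin{equation}\label{5.1}
\sum_j|D_jT_sh_y|\leq2,\qquad \sum_j|J_jT_sh_y|\leq2 .
\end{equation}
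The role of the right side of (\ref{1.3}) is played by the response of the height to a uniform initial tilt,
\begin{equation}\label{5.2}
m_y=\sum_j\partial_jT_th_y .
\end{equation}
By Lemma \ref{le1} (i) it satisfies the one-sided bound
\begin{equation}\label{5.3}
m_y-m_{y-1}=\sum_j\Prob_{r,j}(X_t=y)-1\geq-1 .
\end{equation}

\begin{theorem}\label{th3}
For $2\leq t\leq\sqrt n$ and $y\in\Z_n$,
\begin{equation}\label{5.4}
\|\lambda t\,T_tr_y-m_y\|\leq C(\log n)^Ct^{1/2}.
\end{equation}
\end{theorem}
\begin{proof}
We take $y=0$ and write $h=h_0$. A function is called negligible if its norm is bounded by the right side of (\ref{5.4}).\medskip\\
\textit{(i) the boost.} Set $\beta=\kappa/2\chi$. The function $r_0-\partial_0^*(\chi+\beta r_0)$ has scalar products $0$, $\chi-\chi$, and $\kappa-2\beta\chi$ with $1$, $r_0$, and $r_0^2$. All three vanish. Hence Lemma \ref{le2} can be applied three times, and
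\begin{equation}\label{5.5}
r_0=\partial_0^*(\chi+\beta r_0)+(\partial_0^*)^3\psi
\end{equation}
with a local function $\psi$ of $r_0$. Define
\[
\Psi_k=\sum_{l<n}\sum_xw_l(k-x)\big(A_{x,l}^2+A_{x,l}A_{x,2l}+A_{x,2l}^2\big)\psi_x,\qquad \omega=\sum_xA_{x,n}^3\psi_x .
\]
Telescoping as before, $\sum_x(\partial_x^*)^3\psi_x=D^*\Psi+\omega$. The boost is the vector field
\begin{equation}\label{5.6}
\mathcal B=\sum_kF_k\partial_k,\qquad F_k=\chi+\beta r_k+\Psi_k-\Psi_{k-1}.
\end{equation}
By (\ref{5.5}), its divergence is the conserved total stretch up to a small term,
\begin{equation}\label{5.7}
R=\sum_k\partial_k^*F_k=\sum_kr_k-\omega .
\end{equation}

Let $d(j,k)$ be the distance on the ring. For each $l$, at most $2l$ values of $x$ contribute to $\Psi_k$. By Lemma \ref{le3}, the contribution of scale $l$ to $\Psi_k$ is therefore $O(W^C)$. Its contribution to $\partial_j\Psi_k$ is $O(W^Cl^{-1/2})$ and vanishes unless $d(j,k)<2l$. Summing over $l$, and applying (\ref{4.5}) with $d=3$ to $\omega$,
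\begin{equation}\label{5.8}
|\Psi_k|\leq CW^C\log n,\qquad |\partial_j\Psi_k|\leq\frac{CW^C}{(1+d(j,k))^{1/2}},\qquad |\partial_j\omega|\leq\frac{CW^C}n .
\end{equation}
In particular, every row and every column of the matrix $(\partial_j\Psi_k)$ has Euclidean norm at most $CW^C(\log n)^{1/2}$.\medskip\\
\textit{(ii) the commutator.} Let $f,g\in\mathcal C$ and write $\mathcal E(f,g)=\sum_j\partial_jf\,J_jg$, so that $\langle f,Lg\rangle=-\langle\mathcal E(f,g)\rangle$. Since $\mathcal B^*=R-\mathcal B$,
\[
\langle f,[\mathcal B,L]g\rangle=\big\langle\mathcal E(\mathcal Bf,g)+\mathcal E(f,\mathcal Bg)-R\,\mathcal E(f,g)-f\,\mathcal E(R,g)\big\rangle .
\]
Next, $\partial_j\mathcal Bf=\mathcal B\partial_jf+\sum_k\partial_jF_k\,\partial_kf$. The terms in which $\mathcal B$ acts on first derivatives add up to $\mathcal B\,\mathcal E(f,g)$. Its average cancels that of $R\,\mathcal E(f,g)$. What remains is
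\[
\langle f,[\mathcal B,L]g\rangle=\sum_{j,k}\big\langle\partial_jF_k\,(\partial_kf\,J_jg+\tilde J_jf\,\partial_kg)\big\rangle-\langle f\,\mathcal E(R,g)\rangle .
\]
We insert (\ref{5.6}) and (\ref{5.7}) and use $\sum_jJ_j=0$. Then
\begin{equation}\label{5.9}
\langle f,[\mathcal B,L]g\rangle=-2\beta\langle f,Lg\rangle+\mathcal R(f,g),
\end{equation}
\[
\mathcal R(f,g)=\sum_{j,k}\big\langle\partial_j\Psi_k\,(D_kf\,J_jg+\tilde J_jf\,D_kg)\big\rangle+\sum_j\langle f\,\partial_j\omega\,J_jg\rangle .
\]
\textit{(iii) integration in time.} We have $\mathcal BT_t-T_t\mathcal B=\int_0^tT_s[\mathcal B,L]T_{t-s}\,\dd s$, and $L$ commutes with $T_s$. Thus (\ref{5.9}) gives
\begin{equation}\label{5.10}
\langle f,\mathcal BT_th-T_t\mathcal Bh+2\beta t\,T_tLh\rangle=\int_0^t\mathcal R(T_s^*f,T_{t-s}h)\,\dd s .
\end{equation}
In $\mathcal R$, apply the Schwarz inequality to the sum over the index carried by $T_s^*f$, and (\ref{5.1}) to the sum over the other index. By (\ref{5.8}) and (\ref{4.2}),
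\[
|\mathcal R(T_s^*f,T_{t-s}h)|\leq C(\log n)^C\Big[\Big(\sum_k\|D_kT_s^*f\|^2\Big)^{1/2}+\frac1n\|f\|\Big].
\]
By (\ref{3.4}), the right side of (\ref{5.10}) is at most $C(\log n)^Ct^{1/2}\|f\|$. Therefore
\begin{equation}\label{5.11}
\mathcal BT_th-T_t\mathcal Bh+2\beta t\,T_tLh\quad\text{is negligible.}
\end{equation}
\textit{(iv) boundary terms.} Set $U=T_th-h$ and $\xi_j=\partial_jU$. Since $\sum_j\partial_jh=0$ and $\sum_jr_j\partial_jh=h$,
\begin{equation}\label{5.12}
\mathcal BT_th-T_t\mathcal Bh=\chi m_0+\beta\Big(\sum_jr_j\xi_j-U\Big)+\sum_k\Psi_kD_kT_th-T_t\sum_k\Psi_kD_kh .
\end{equation}
We show that all terms on the right except $\chi m_0$ are negligible. For the last two this follows from (\ref{5.1}) and (\ref{5.8}).

The numbers $\partial_jh$ are constants, and $\xi_j=\E_{r,j}(\partial_{X_t}h-\partial_jh)$. The number of jumps of $X$ up to time $t$ is dominated by a Poisson variable $\mathsf N$ of mean $c_+t$. Hence $|\xi_j|\leq\sum_k|D_kh|\,\Prob(\mathsf N\geq d(j,k))$. Together with (\ref{5.1}) this gives
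\begin{equation}\label{5.13}
|\xi_j|\leq2,\qquad \sum_j|\xi_j|\leq Ct,\qquad \sum_j|\xi_j-\xi_{j+1}|\leq4 .
\end{equation}
As $\langle U\rangle=0$, the Poincar\'e inequality for $\mu$ yields $\|U\|^2\leq c_-^{-1}\sum_j\|\xi_j\|^2\leq Ct$.

For the remaining term let $l=\lceil t\rceil$ and write $r_j=\bar r_j+H_j-H_{j+1}$, where
\[
\bar r_j=\frac1l\sum_{i=0}^{l-1}r_{j+i},\qquad H_j=\frac1l\sum_{i=1}^{l-1}(r_j+\dots+r_{j+i-1}).
\]
Then $|\bar r_j|\leq Wl^{-1/2}$ and $|H_j|\leq Wl^{1/2}$. Summation by parts and (\ref{5.13}) give $|\sum_jr_j\xi_j|\leq CWt^{1/2}$, which is negligible.\medskip\\
\textit{(v) conclusion.} From (\ref{3.2}),
\[
Lh=-\frac\gamma\chi r_0+\phi+\frac\gamma n\sum_jV_j',\qquad \phi=pV_1'-qV_0'+\frac\gamma\chi r_0 .
\]
Since $\langle V_j'\rangle=0$ and $\langle V_j',r_j\rangle=1$, we have $\langle\phi\rangle=0$ and $\dot\phi=0$. So $t\,T_t\phi$ is negligible by Proposition \ref{pro1}. The last term of $Lh$ has norm at most $Cn^{-1/2}\leq C/t$. By (\ref{5.11}) and (\ref{5.12}), $\chi m_0-2\beta\gamma\chi^{-1}t\,T_tr_0$ is negligible. Finally, $2\beta\gamma\chi^{-2}=\lambda$.
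\end{proof}

We now combine (\ref{5.4}) with the Oleinik inequality (\ref{5.3}). This is where the exponent $2/3$ appears.

\begin{pro}\label{pro2}
Let $\lambda\neq0$, let $t$ be large, and let $t^2\leq n<2t^2$. Then (\ref{2.6}) holds on the ring, and so does (\ref{2.7}) for $|j|\leq t$.
\end{pro}
\begin{proof}
Let $\Phi(x)=x|x|$. For all real $x,x'$,
\[
\tfrac12(x-x')^2\leq|\Phi(x)-\Phi(x')|\leq|x-x'|\,(|x|+|x'|).
\]
For $0\leq j\leq t$ set $\Delta=\Phi(m_j)-\Phi(m_0)$. By (\ref{5.3}), $m_j\geq m_0-j$. Since $\Phi$ is increasing, the negative part of $\Delta$ satisfies $\Delta_-\leq j(|m_j|+|m_0|)$. By rotation invariance $\langle\Delta\rangle=0$. Hence
\begin{equation}\label{5.14}
\|m_j-m_0\|^2\leq2\langle|\Delta|\rangle=4\langle\Delta_-\rangle\leq8j\,\|m_0\| .
\end{equation}
Let $N=\lceil t^{2/3}\rceil$ and $\bar m=N^{-1}\sum_{j=0}^{N-1}m_j$. Since $T_t$ is a contraction, (\ref{5.4}) gives
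\[
\|\bar m\|\leq|\lambda|\,t\,(\chi/N)^{1/2}+C(\log t)^Ct^{1/2}\leq CN .
\]
By (\ref{5.14}), $\|m_0\|\leq CN+(8N\|m_0\|)^{1/2}$, and therefore $\|m_0\|\leq CN$. Inserting this back in (\ref{5.14}),
\[
\|m_0\|\leq Ct^{2/3},\qquad \|m_j-m_0\|\leq C|j|^{1/2}t^{1/3}\quad\text{for }|j|\leq t .
\]
Now use (\ref{5.4}) once more and divide by $|\lambda|t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
For bounded $t$ there is nothing to prove. For large $t$ choose $n$ with $t^2\leq n<2t^2$. By Appendix \ref{appB}, Propositions \ref{pro1} and \ref{pro2} carry over to $\Z$ with an error $C\ee^{-t}$. For $|j|>t$, (\ref{2.7}) follows from (\ref{2.6}).
\end{proof}

\section{Changing the viscosity}\label{sec6}

We return to general $\nu\geq1$ and write $S^\nu(j,t)=\langle r_0,T_tr_j\rangle$. By (\ref{4.1}), $r_0=\partial_0^*\sigma(r_0)$ with $\sigma\geq0$ and $\langle\sigma\rangle=\chi$. By Lemma \ref{le1} (i),
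\begin{equation}\label{6.1}
S^\nu(j,t)=\big\langle\sigma(r_0)\,\Prob_{r,0}(X_t=j)\big\rangle .
\end{equation}
Thus $\chi^{-1}S^\nu(\cdot,t)$ is a probability distribution. Its Fourier transform depends only weakly on $\nu$, as long as the diffusive length $\sqrt{\nu t}$ is small compared to the wavelength.

\begin{pro}\label{pro3}
Let $\hat S^\nu(\theta,t)=\sum_j\ee^{\ii\theta j}S^\nu(j,t)$ for $\theta\in(2\pi/n)\Z$. With $C$ independent of $\nu$,
\begin{equation}\label{6.2}
|\hat S^\nu(\theta,t)-\hat S^1(\theta,t)|\leq C|\theta|\,(1+\nu|\theta|)\sqrt{\nu t}.
\end{equation}
\end{pro}
\begin{proof}
We bound the derivative in $\nu$ for $\nu>1$, where $a>0$. Set $g=\sum_j\ee^{\ii\theta j}r_j$ and $G_s=T_{t-s}g$.\medskip\\
\textit{(i) the derivative.} We have $n\hat S^\nu=\langle\bar g\,T_tg\rangle$ and $\partial_\nu L=-\frac12\sum_jD_j^*D_j$. By the Duhamel formula and Lemma \ref{le1} (iii),
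\[
n\,\partial_\nu\hat S^\nu=-\frac12\int_0^t\big\langle\bar g\;T_sD^*(DG_s)\big\rangle\,\dd s=-\frac12\int_0^t\sum_k\big\langle D_k\bar g\;(Q_sDG_s)_k\big\rangle\,\dd s .
\]
Since $|D_k\bar g|\leq|\theta|$,
\begin{equation}\label{6.3}
|\partial_\nu\hat S^\nu|\leq\frac{|\theta|}{2n}\int_0^t\E\sum_j\rho_j(s)\,|D_jG_s|\,\dd s .
\end{equation}
Here and in the next two steps, derivatives of $G_s$ are evaluated at $r(s)$.\medskip\\
\textit{(ii) a martingale.} By Lemma \ref{le1} (iv), $s\mapsto K_{Y_s}G_s$ is a martingale for every starting point of $Y$. It is bounded by $|K_jg|=|a-b\ee^{\ii\theta}|\leq\gamma+\nu|\theta|$. So the expected sum of its squared jumps is at most $(\gamma+\nu|\theta|)^2$. A step of $Y$ from $j$ to $j-1$ has rate at least $ac_-$ and changes the martingale by $-J_jG_s$. Summing over the $n$ starting points,
\begin{equation}\label{6.4}
ac_-\int_0^t\E\sum_j\rho_j(s)\,|J_jG_s|^2\,\dd s\leq n\,(\gamma+\nu|\theta|)^2 .
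\end{equation}
\textit{(iii) from $J$ to $D$.} Let $\tau=a/b<1$. Then $D_j=b^{-1}\sum_{k\geq0}\tau^kJ_{j-k}$, and $\rho_j\leq\tau^{-k}\rho_{j-k}$ by Lemma \ref{le1} (v). By the Schwarz inequality and (\ref{3.5}),
\[
\sum_j\rho_j|J_{j-k}G_s|\leq\tau^{-k/2}\sqrt n\,\Big(\sum_j\rho_j|J_jG_s|^2\Big)^{1/2}.
\]
We multiply by $b^{-1}\tau^k$ and sum over $k$. Since $b(1-\sqrt\tau)\geq\gamma/2$,
\begin{equation}\label{6.5}
\sum_j\rho_j|D_jG_s|\leq\frac{2\sqrt n}\gamma\Big(\sum_j\rho_j|J_jG_s|^2\Big)^{1/2}.
\end{equation}
Combining (\ref{6.3}), (\ref{6.4}), and (\ref{6.5}),
\[
|\partial_\nu\hat S^\nu|\leq|\theta|\Big(1+\frac{\nu|\theta|}\gamma\Big)\Big(\frac{2t}{c_-(\nu-\gamma)}\Big)^{1/2}.
\]
Since $\gamma\leq1$ and $\hat S^\nu$ is continuous at $\nu=1$, integration in $\nu$ gives (\ref{6.2}).
\end{proof}

By Appendix \ref{appB}, $\chi^{-1}S^\nu(\cdot,t)$ is a probability distribution on $\Z$ as well, and there (\ref{6.2}) holds for all real $\theta$.

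\section{From weak to pointwise convergence}\label{sec7}

We are now on $\Z$ and assume $\lambda\neq0$. Set $N=(\Gamma t)^{2/3}$ and
\[
\Sigma^\nu_t=\chi^{-1}\sum_jS^\nu(j,t)\,\delta_{(j-vt)/N}.
\]

\begin{pro}\label{pro4}
As $t\to\infty$, $\Sigma_t^1$ converges weakly to $\fk(w)\dd w$.
\end{pro}
\begin{proof}
Fix $s>0$ and choose $\nu=\gamma\sqrt M$ with $M=\lfloor(\gamma t/s)^{2/3}\rfloor$. This is the weakly asymmetric scaling. As explained in Appendix \ref{appA}, $\Sigma_t^\nu$ converges weakly, as $t\to\infty$, to a probability measure $\Sigma^{\mathrm B}_s$, and $\Sigma_s^{\mathrm B}$ converges weakly to $\fk(w)\dd w$ as $s\to\infty$.

Apply (\ref{6.2}) with $\theta=z/N$. Then $\nu|\theta|\to0$ and $|\theta|\sqrt{\nu t}\leq C|z|s^{-1/6}$. Hence
\[
\limsup_{t\to\infty}\Big|\int\ee^{\ii zw}\,\Sigma^1_t(\dd w)-\int\ee^{\ii zw}\,\Sigma_s^{\mathrm B}(\dd w)\Big|\leq C|z|s^{-1/6}.
\]
Let $s\to\infty$ and use L\'evy's continuity theorem.
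\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
\textit{(i) reduction to the stretch.} We may assume $\langle\phi\rangle=\langle\psi\rangle=0$. The covariance in (\ref{2.4}) equals $\langle T_{t/2}^*\psi,T_{t/2}\phi_j\rangle$. By reflection, Theorem \ref{th2} also holds for $T_t^*$. Thus (\ref{2.5}) and (\ref{2.6}) give, uniformly in $j$,
\[
\langle T_{t/2}^*\psi,T_{t/2}\phi_j\rangle=\dot\psi\,\dot\phi\,S(j,t)+O\big(t^{-5/6}(\log t)^C\big).
\]
The error is $o(1/N)$, so it suffices to treat $S$.\medskip\\
\textit{(ii) equicontinuity.} We have $S(j,t)=\langle T^*_{t/2}r_0,T_{t/2}r_j\rangle$. By (\ref{2.6}) and (\ref{2.7}), uniformly in $j$ and $k$,
\begin{equation}\label{7.1}
NS(j,t)\leq C,\qquad N|S(j,t)-S(k,t)|\leq C\big(|j-k|/N\big)^{1/2}+o(1).
\end{equation}
By Proposition \ref{pro4} this bound passes to the limit, so $\fk$ is uniformly continuous.\medskip\\
\textit{(iii) mollification.} Let $\eta$ be a smooth, even probability density supported in $[-\delta,\delta]$. By (\ref{7.1}),
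\[
\chi\,(\eta*\Sigma^1_t)\Big(\frac{j-vt}N\Big)=\sum_k\eta\Big(\frac{j-k}N\Big)S(k,t)=NS(j,t)+O(\sqrt\delta)+o(1),
\]
uniformly in $j$. The translates of $\eta$ are uniformly bounded and equicontinuous. Hence Proposition \ref{pro4} implies that $\eta*\Sigma_t^1\to\eta*\fk$ uniformly on $\R$. Let first $t\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
(i) By (\ref{2.5}) it suffices to take $\phi=r_0$. The upper bound is (\ref{2.6}). For the lower bound,
\[
S(j,2t)\leq\|T_t^*r_0\|\,\|T_tr_0\|\leq Ct^{-1/3}\|T_tr_0\| ,
\]
and $\max_jS(j,2t)$ is of order $t^{-2/3}$ by Theorem \ref{th1}.\smallskip\\
(ii) Two values of the integrand at time lag $u$ are displaced by $vu+O(1)$ sites. By Theorem \ref{th1} their covariance is $(\Gamma u)^{-2/3}\big(\chi\dot\phi^2\fk(0)+o(1)\big)$. Now use $2\int_0^t(t-u)u^{-2/3}\dd u=\frac92t^{4/3}$.\smallskip\\
(iii) By Lemma \ref{le1} (i) and Appendix \ref{appB}, $\Prob(X_t=j)=\langle V'(r_0),T_tr_j\rangle$. Apply Theorem \ref{th1} with $\psi=V'(r_0)$, for which $\dot\psi=1/\chi$.
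\end{proof}

\appendix
\section{Appendix: Weak asymmetry and non-universal constants}\label{appA}

We derive the two limits used in the proof of Proposition \ref{pro4} from published results.\medskip\\
\textit{(i) the stationary KPZ equation.} Let $H(x,s)$ be the Cole-Hopf solution of
\[
\partial_sH=\tfrac12\partial_x^2H+\tfrac12(\partial_xH)^2+\dot W ,
\]
where $\dot W$ is space-time white noise and $H(\cdot,0)$ is a two-sided standard Brownian motion. Bal\'azs, Quastel, and Sepp\"al\"ainen \cite{BQS} prove that the covariance of $\partial_xH$ at time lag $s$ is a symmetric probability measure, equal to $\frac12\partial_x^2\Var H(x,s)$ as a distribution. By Borodin, Corwin, Ferrari, and Vet\H o \cite{BCFV}, Theorem 2.17, for every $w\in\R$
\begin{equation}\label{A.1}
(s/2)^{-1/3}\big(H(2^{1/3}s^{2/3}w,s)+s/24\big)
\end{equation}
converges in law to $F_w$ as $s\to\infty$. Corwin and Ghosal \cite{CG}, Section 1.2, prove that for $w=0$ the exponential moments of (\ref{A.1}) stay bounded as $s\to\infty$. Since $H(x,s)-H(0,s)$ is a centered Gaussian of variance $|x|$, the fourth moments of (\ref{A.1}) stay bounded locally uniformly in $w$.

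The variance of (\ref{A.1}) therefore converges to $g_{\mathrm{BR}}(w)$, pointwise and locally boundedly. Differentiating twice, the covariance measure of $\partial_xH$, with $x$ measured in units of $2^{1/3}s^{2/3}$, converges to $\frac14g_{\mathrm{BR}}''=\fk$ as a distribution. All these measures have mass one, so the convergence is weak.\medskip\\
\textit{(ii) the weakly asymmetric chain.} The process (\ref{3.1}) at time $t$ has the law of the original chain with asymmetry $\gamma/\nu$ at time $\nu t$. For $\nu=\gamma\sqrt M$ and $t=M^{3/2}s/\gamma$, these are $M^{-1/2}$ and $M^2s$. Consider the fields
\[
u^M_s(\eta)=M^{-1/2}\sum_j\eta\big((j-vt)/M\big)\,r_j(t).
\]
By \cite{DGP}, Theorem 1.1, whose assumptions follow from (\ref{2.1}), $u^M$ converges in law in $C([0,s_0],\mathcal S'(\R))$ for every $s_0$. The limit is the stationary energy solution of
\begin{equation}\label{A.2}
\partial_su=\frac1{2\chi}\partial_x^2u+\frac{\kappa}{2\chi^3}\partial_xu^2+\partial_x\dot W .
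\end{equation}
(The sign of the nonlinearity differs from \cite{DGP} by a reflection, since there $p>q$.) By Gubinelli and Perkowski \cite{GP}, $u$ has the law of the Cole-Hopf solution. Explicitly, it has the law of $\pm(\chi/A)^{1/2}(\partial_xH)(x/A,s/B)$ with $A=\chi^3/\kappa^2$ and $B=\chi A^2$. Thus the covariance of $u$ at time lag $s$ is $\chi$ times a probability measure $\Lambda_s$. Let $\Sigma_s^{\mathrm B}$ be $\Lambda_s$ with $x$ measured in units of
\[
2^{1/3}A\,(s/B)^{2/3}=(\Gamma s/\gamma)^{2/3}.
\]
By (i), $\Sigma_s^{\mathrm B}\to\fk(w)\dd w$ weakly as $s\to\infty$.

Finally let $M\to\infty$ and $s'\to s$, where $t=M^{3/2}s'/\gamma$. For test functions $\eta,\tilde\eta\in C_c^\infty(\R)$ the fields have bounded fourth moments. Hence $\E\big(u^M_{s'}(\eta)u_0^M(\tilde\eta)\big)$ converges to the corresponding covariance of $u$. Replacing a Riemann sum by its integral, this reads
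\[
\chi^{-1}\sum_jS^\nu(j,t)\,\varphi\big((j-vt)/M\big)\to\int\varphi\,\dd\Lambda_s,\qquad \varphi(x)=\int\eta(x+y)\tilde\eta(y)\,\dd y .
\]
Such functions $\varphi$ are dense in $C_0(\R)$, and all measures involved have mass one. Since $N=M(\Gamma s'/\gamma)^{2/3}$, it follows that $\Sigma_t^\nu\to\Sigma_s^{\mathrm B}$ weakly.

\section{Appendix: From the ring to the line}\label{appB}

Let $r(t)$ solve (\ref{3.1}) on $\Z$ and let $r^{(n)}(t)$ solve it on the ring, with the same initial values and Brownian motions for $-n/2<j\leq n/2$. Set
\[
e_k(t)=\max_{|j|\leq k}\big(\E|r_j(t)-r_j^{(n)}(t)|^4\big)^{1/4}.
\]
By stationarity $e_k\leq C$. For $k\leq n/2-2$ the noise cancels in the difference, and $e_k(t)\leq2\nu c_+\int_0^te_{k+1}(s)\,\dd s$. Iterating,
\begin{equation}\label{B.1}
e_{n/4}(t)\leq C\,(2\nu c_+t)^d/d!,\qquad d=n/4-1 .
\end{equation}

For $\nu=1$, $n\geq t^2$, and large $t$, the right side is at most $C\ee^{-t}$. Let $\phi$ be a local function and $|j|\leq t$. By the mean value theorem and H\"older's inequality, $\phi_j(r(t))$ and $\phi_j(r^{(n)}(t))$ differ by at most $C\ee^{-t}$ in $L^2$. Conditioning on the initial values, the same is true of the two versions of $T_t\phi_j$. This was used in the proof of Theorem \ref{th2}.

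Now fix $\nu$ and $t$ and let $n\to\infty$. By (\ref{B.1}), the ring covariance $S^\nu(j,t)$ converges to the one on $\Z$. By (\ref{6.1}) it lies between $0$ and $\chi\,\Prob(\mathsf N\geq|j|)$, with $\mathsf N$ a Poisson variable of mean $\nu c_+t$. So the convergence holds in $\ell^1$, and the total mass $\chi$ and the bound (\ref{6.2}) pass to the limit. The jump rates of $X$ are bounded Lipschitz functions of the stretches, so the law of $X_t$ converges as well. This extends the identity $\Prob(X_t=j)=\langle V'(r_0),T_tr_j\rangle$ to $\Z$.

\end{document}
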